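# DIFFERENTIATION OF SRB STATES FOR SECTIONAL HYPERBOLIC FLOWS.

Claude

*Autonomous unpublished manuscript*

> **Abstract.** Let $\mathcal X,X$ be $\mathcal C^r$ vector fields, $r>2$, and suppose that $\mathcal X$ has a sectional hyperbolic attractor, possibly containing equilibria. Let $\rho_a$ be the SRB measure of the flow $(f_a^t)$ of $\mathcal X+aX$. For smooth $A$ we prove that $a\mapsto\rho_a(A)$ is $\mathcal C^p$ near $0$ for all $p<\min(r-1,\gamma)$, where $\gamma>1$ is a ratio of eigenvalues at the equilibria. Neither $r-1$ nor $\gamma$ can be increased. The derivative at $a=0$ is the value at $\omega=0$ of the meromorphic continuation of
> $$\int_0^\infty e^{i\omega t}dt\int\rho_0(dx)\,X(x)\cdot\nabla_x(A\circ f_0^t).$$
> In particular the classical Lorenz attractor has linear response, and response up to the fourth order.

**1. Introduction.**

The *basin* of an invariant probability measure $\rho$ of a flow $(f^t)$ is the set of points $x$ such that
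$$\lim_{T\to\infty}\frac1T\int_0^TA(f^tx)\,dt=\rho(A)$$
for all continuous $A$. We call $\rho$ an SRB state when its basin has positive Lebesgue measure. The problem of linear response asks whether $\rho(A)$ is differentiable with respect to the vector field, and what the derivative is. Ruelle [24] solved it for Axiom A attractors.

The Lorenz attractor is not of this type. It contains an equilibrium, it is not structurally stable, and no fixed symbolic dynamics describes its perturbations. It is however *sectional hyperbolic* [20], as are all nontrivial Axiom A attractors. We extend Ruelle's theorem to this class, in any dimension (Theorem A), and show that the exponent of smoothness obtained is optimal (Theorem B).

The idea is to approximate $\rho_a(A)$ by an expectation $F_n(a)$ at times of order $n$. The error is exponentially small in $n$, uniformly in $a$. On the other hand, a shadowing argument shows that the $\mathcal C^p$ norm of $F_n$ grows subexponentially. Interpolation then gives the smoothness of the limit. We need neither a smooth stable foliation, nor linearization at the equilibria, nor mixing.

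We write $X(x)\cdot\nabla_xA=(D_xA)X(x)$. For noninteger $p$, $\mathcal C^p$ is the Hölder class.

**2. Differentiability of SRB states with and without equilibria.**

For an Axiom A attractor, $\mathcal C^r$ fields with $r\ge3$, and $A\in\mathcal C^{r-1}$, Theorem A of [24] states that $a\mapsto\rho_a(A)$ is $\mathcal C^{r-2}$, with the derivative described in the abstract. Transfer operator proofs of linear and higher response are due to Butterley and Liverani [12] for Anosov flows, and to Gouëzel and Liverani [16] for hyperbolic diffeomorphisms. Dolgopyat [14] treated certain partially hyperbolic systems. These results do not cover attractors with equilibria.

For Lorenz flows, and for sectional hyperbolic attractors in general, $\rho_a$ is known to be continuous in $a$ [1], [7], [2]. A modulus of continuity for some Lorenz-like maps is given in [15]. Differentiability was supported by numerical evidence [22], [19], but to my knowledge had not been proved. The closest rigorous work is that of Bahsoun and Galatolo [6] (see also [21]). They found that a cusp restores linear response for tent-like interval maps, and suggested that this could be relevant to Lorenz flows. The same mechanism is at work here.

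Several tools are borrowed. Cones in Fourier space come from Baladi and Tsujii [9], and atomic decompositions were applied to transfer operators by Arbieto and Smania [5]. Averaging in time to control the flow direction is used in [12], and Proposition 13 is in the spirit of Keller and Liverani [18]. Reweighting the normal bundle near equilibria goes back to Liao; see Bonatti and da Luz [10]. Volumes are estimated by a pressure as in Bowen and Ruelle [11]. Shadowing with time change is used to compute response in [27].

**3. Sectional hyperbolic attracting sets.**

Let $\mathcal X,X$ be vector fields on a compact manifold $M$, and $(f_a^t)$ the flow of $\mathcal X_a=\mathcal X+aX$. Let $U$ be an open set with smooth boundary, along which $\mathcal X$ points strictly inward, and put $\Lambda_a=\bigcap_{t\ge0}f_a^tU$.

The set $\Lambda_0$ is *sectional hyperbolic* if its equilibria are hyperbolic and there is a continuous invariant splitting $T_{\Lambda_0}M=E^s\oplus E^{cu}$, with $\dim E^{cu}=u+1\ge2$, such that for some $C,\lambda>0$ and all $t\ge0$
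$$\|Df_0^t|E_x^s\|\cdot\max\big(1,\|Df_0^{-t}|E^{cu}_{f_0^tx}\|\big)\le Ce^{-\lambda t},$$
$$|Df_0^tv\wedge Df_0^tv'|\ge C^{-1}e^{\lambda t}|v\wedge v'|\qquad(v,v'\in E_x^{cu}).\tag{1}$$

At an equilibrium $\sigma\in\Lambda_0$, the real parts of any two eigenvalues of $D_\sigma\mathcal X|E^{cu}$ have positive sum. So at most one of these eigenvalues has negative real part. If there is one, say $-\lambda_\sigma$, we call $\sigma$ *Lorenz-like* and put
$$\gamma_\sigma=\lambda_\sigma^{-1}\times(\text{sum of the eigenvalues of }D_\sigma\mathcal X\text{ with positive real part})>1.$$
Let $\gamma$ be the least $\gamma_\sigma$, with $\gamma=\infty$ if there is no Lorenz-like equilibrium. We assume:

**(H)** *$(f_0^t)$ has an SRB measure $\rho_0$ whose basin has full Lebesgue measure in $U$.*

This holds automatically if $\mathcal X$ is $\mathcal C^2$ and $\Lambda_0$ is an attractor, i.e., is transitive. See [13], Theorem I, and [4] in dimension 3.

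**4. Theorem A.**

*Let $\mathcal X,X$ be $\mathcal C^r$, with $r>2$ real, and let $\Lambda_0$ be sectional hyperbolic and satisfy* (H). *For small $a$, the flow $(f_a^t)$ has an SRB measure $\rho_a$ whose basin has full measure in $U$.*

*If $A\in\mathcal C^q(M)$, $q>1$, then for every*
$$p<\min(q,\ r-1,\ \gamma)$$
*the function $a\mapsto\rho_a(A)$ is $\mathcal C^p$ in a neighborhood of $0$. In particular it is $\mathcal C^1$. The improper integral*
$$\Psi(\omega)=\int_0^\infty e^{i\omega t}dt\int\rho_0(dx)\,X(x)\cdot\nabla_x(A\circ f_0^t)$$
*converges for ${\rm Im}\,\omega>0$. It extends meromorphically to a half-plane ${\rm Im}\,\omega>-\delta_*$ with $\delta_*>0$, has no pole at $0$, and*
$$\frac d{da}\rho_a(A)\Big|_{a=0}=\Psi(0).$$

If the integral converges at $\omega=0$, it equals the derivative, by Abel's theorem. Under the hypotheses of [24] we have $\gamma=\infty$, and $\mathcal C^{r-2}$ is improved to $\mathcal C^{r-1-\varepsilon}$.

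**5. Corollary.**

*Let the parameters of the Lorenz equations*
$$\dot x=c_1(y-x),\qquad\dot y=c_2x-y-xz,\qquad\dot z=xy-c_3z$$
*vary along any line through $(10,28,8/3)$. For $A\in\mathcal C^5$, the SRB average of $A$ is $\mathcal C^4$ near this point, and its first derivative there is $\Psi(0)$.*

By Tucker's computer-assisted theorem [25] (see also [4]), these equations have a sectional hyperbolic attractor whose only equilibrium is the origin. There $\gamma=\frac3{16}(\sqrt{1201}-11)=4.43\ldots$

**6. Theorem B.**

(i) *For each $\gamma>1$ there are $\mathcal C^\infty$ data $\mathcal X,X,A$, with $\Lambda_0$ a transitive geometric Lorenz attractor of exponent $\gamma$, such that for small $|a|$ we have $\rho_a(A)=0$ if $a\le0$, and $\rho_a(A)\ge ca^\gamma$ if $a>0$. Here $c>0$.*

(ii) *If transitivity is replaced by* (H), *and several equilibria are allowed, the lower bound can be made $ca^\gamma\log(1/a)$. Then $a\mapsto\rho_a(A)$ is not $\mathcal C^\gamma$.*

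(iii) *For each $r\ge2$ there are $\mathcal C^r$ fields with an Axiom A attractor, and $A\in\mathcal C^\infty$, such that $a\mapsto\rho_a(A)$ is not $\mathcal C^p$ near $0$ for any $p>r-1$. For $r=2$ it can fail to be Lipschitz.*

So the condition $r>2$ is necessary, and for $\mathcal C^\infty$ data the range $p<\gamma$ is exact. I do not decide the endpoints $p=r-1$ (for $r>2$) and $p=q$. Theorem B is proved in the Appendix.

**7. Normalizations and cones.**

Fix a noninteger $p$ with $1<p<\min(q,r-1,\gamma)$. The parameter $a$ is always small. Constants implied by $\lesssim$ and $\asymp$ do not depend on $a$, nor on times, points or scales. Other dependences are shown by subscripts, as in $C_T$.

We may work with compactly supported fields on $\mathbf R^d$. Indeed, embed $M$ in $\mathbf R^d$ and identify a tubular neighborhood with a disk bundle in the normal bundle. Lift $\mathcal X$ and $X$ horizontally, add to $\mathcal X$ a strong linear contraction of the fibers, and cut off. This only enlarges $E^s$.

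A *plane* will mean a linear subspace of dimension $u+1$. Let $E(y)$ be a smooth field of planes near $\Lambda_0$ approximating $E^{cu}$, and put
$$\mathsf C_j(y)=\{v:{\rm dist}(v,E(y))\le j\theta|v|\},\qquad\mathsf N_j(y)=\{\xi:{\rm dist}(\xi,E(y)^\perp)\le j\theta|\xi|\}.$$
Here $\theta<1/10$ is so small that $\mathsf C_5\cap E^s=\mathsf N_5\cap(E^s)^\perp=\{0\}$ on $\Lambda_0$. If a plane $P$ lies in $\mathsf C_1(y)$, then $P^\perp\subset\mathsf N_1(y)$.

Write $y'=f_a^ty$, $D=D_yf_a^t$, and $m(D)=\min\{|Dv|:v\in\mathsf C_4(y),|v|=1\}$. After changing the unit of time, shrinking $U$ and adjusting $\lambda$, we have for $y\in\bar U$ and $t\ge1$:

**(C1)** $D\mathsf C_4(y)\subset\mathsf C_1(y')$. The inverse transpose of $D$ maps $\mathsf N_4(y)$ into $\mathsf N_1(y')$ and expands its vectors by at least $e^{\lambda t}$.

**(C2)** If $Dv\notin\mathsf C_1(y')$, then $|Dv|\le e^{-\lambda t}\min(1,m(D))|v|$.

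**(C3)** If the span of $v,v'$ lies in $\mathsf C_4(y)$, then $|Dv\wedge Dv'|\ge e^{\lambda t}|v\wedge v'|$.

For Lorenz-like $\sigma$, choose $\lambda_\sigma^-<\lambda_\sigma<\lambda_\sigma^+$ with
$$p\lambda_\sigma^+<\gamma_\sigma\lambda_\sigma^-.\tag{2}$$
We may also assume the following, for $1\le t\le2$ and $y$ in a small ball $B'_\sigma$ around an equilibrium $\sigma$:

**(C4)** If $\sigma$ is Lorenz-like, then $m(D)\ge e^{-\lambda_\sigma^+t}$, and $|\det(D|P)|\ge e^{(\gamma_\sigma-1)\lambda_\sigma^-t}$ for all planes $P\subset\mathsf C_4(y)$. Otherwise $m(D)\ge1$.

To obtain these properties, first take $a=0$, $E=E^{cu}$ and $y\in\Lambda_0$ (or $y=\sigma$). They then follow from (1), with room to spare, for $T_0\le t\le2T_0$ with $T_0$ large. They persist under small changes of $a,E,y$. Properties (C1)–(C3) extend to $t\ge T_0$ by composition. Finally take $T_0$ as unit of time.

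By the usual cone criterion, $\Lambda_a$ is sectional hyperbolic, and $E^{cu}$ is the only plane at a point of $\Lambda_a$ whose backward iterates all lie in $\mathsf C_4$.

Fix a compact $U_0\subset U$ containing $f_a^t\bar U$ for all $t\ge1$, and $\chi\in\mathcal C_c^\infty(U)$ with $0\le\chi\le1$ and $\chi=1$ on $U_0$.

**8. Averaging in time.**

Let $\mathcal L_a^t$ be the push-forward by $f_a^t$, acting on the dual of $\mathcal C^1$. Functions are regarded as densities. Fix a smooth probability density $g$ supported in $(1,2)$, with mean $\bar t$. Let $g_n$ be its $n$-th convolution power, and $\bar g_n(t)=\int_t^\infty g_n$. For $z\in\mathbf C$ put
$$Q_{a,z}=\int g(t)e^{-zt}\mathcal L_a^t\,dt,\qquad Q_a=Q_{a,0},\qquad\tilde A_z=\int_0^2\bar g_1(t)e^{-zt}A\circ f_a^t\,dt.$$
For a measure $\mu$, a telescoping sum gives
$$\sum_{j=0}^{n-1}(Q_{a,z}^j\mu)(\tilde A_z)=\int_0^\infty\bar g_n(t)e^{-zt}\mu(A\circ f_a^t)\,dt.\tag{3}$$
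The variance of $g_n$ is $O(n)$, and the local limit theorem applies. Hence, for each $t$,
$$\|\bar g_n-1_{[0,n\bar t]}\|_{L^1(0,\infty)}=O(\sqrt n),\qquad\|g_n(\cdot-t)-g_n\|_{L^1}\to0.\tag{4}$$

**9. The spaces $\mathcal B_{a,\alpha}$.**

Let $L$ bound $\|D\mathcal X_a\|$, let $K=1+2L/\lambda$, and take $0<\alpha\le\alpha_0=1/(2K+4)$. For $y\in\bar U$ and $0<\ell\le1$ define
$$\beta(y)=\big({\rm dist}(\mathcal X_a(y),E(y))-2\theta|\mathcal X_a(y)|\big)_+,$$
$$w(y,\ell)=\big[\ell(\ell+|\mathcal X_a(y)|)\big]^{-\alpha}\big(1+\beta(y)/\ell\big)^{K\alpha}.$$
The square bracket represents an area, which the flow expands. The other factor handles the points of $U$ where $\mathcal X_a$ is outside the cone.

The functions $\beta$ and $|\mathcal X_a|$ are Lipschitz. If $t\ge1$ and $\beta(f_a^ty)>0$, then $\beta(y)\asymp|\mathcal X_a(y)|$ by (C1). Therefore, for $1\le t\le T$,
$$\ell^{-\alpha}\lesssim w(y,\ell)\lesssim\ell^{-(K+2)\alpha}\le\ell^{-1/2},\qquad w(y,\ell/2)\le\sqrt2\,w(y,\ell),$$
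$$w(y,\ell)\lesssim(1+|y-x|/\ell)^{1/2}w(x,\ell),\qquad w(f_a^ty,\ell)\le C_Tw(y,\ell).\tag{5}$$

A *profile* is a $\mathcal C^2$ function $k(\eta)$ on $\mathbf R^d$ whose derivatives of order $\le2$ are bounded by $(1+|\eta|)^{-d-4}$. Put $k_{x,\ell}(y)=\ell^{-d}k((y-x)/\ell)$ and $k_\ell=k_{0,\ell}$. An *atom* is a function $\chi k_{x,\ell}$, with $x\in\bar U$ and $0<\ell\le1$, together with a *cost*. There are two types:

- Type I: $k$ is any profile, and the cost is $w(x,\ell)$.
- Type II: $\hat k$ is supported in $\mathsf N_4(x)\cap\{|\xi|\ge1/2\}$, and the cost is $\ell^{1/4}$.

The norm of an atom in $(\mathcal C^1)^*$ is $\lesssim$ its cost; for type II use $\int k=0$. Let $\mathcal B_{a,\alpha}\subset(\mathcal C^1)^*$ be the space of sums $\sum c_i\mathfrak a_i$ of atoms with $\sum|c_i|\,{\rm cost}(\mathfrak a_i)<\infty$. The infimum of the last sum is a complete norm, written $\|\cdot\|_{a,\alpha}$ or $\|\cdot\|$. By (5), if $(K+2)\alpha\le\alpha_0$,
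$$\|\mu\|_{a,\alpha}\lesssim\|\mu\|_{a',(K+2)\alpha}\qquad\text{for all small }a,a'.\tag{6}$$

Fix $\epsilon>0$ such that, for $x\in U_0$, the ball $B(x,\epsilon)$ lies in $U$ and $\mathsf N_3(x)\subset\mathsf N_4(y)$ for $y$ in this ball. We also require $|\mathcal X_a(y)|\asymp|y-x|$ there if $x$ is an equilibrium.

**10. Lemma.** *Let $H\in W^{1,1}(\mathbf R^d)$, $0<\ell\le1$, $x\in U_0$, and $\tau(H)=\int_{|y-x|>\epsilon/2}(|H|+|\nabla H|)$.*

(i) $\|\chi H\|\lesssim\int_U(|H|+\ell|\nabla H|)\,w(y,\ell)\,dy$.

(ii) *If $P\subset\mathsf C_1(x)$ is a plane, and $\nabla_P$ is the gradient along $P$, then*
$$\|\chi H\|\lesssim\int_{B(x,\epsilon)}(|H|+\ell|\nabla_PH|)\,w(y,\ell)\,dy+\tau(H).$$

(iii) *If $\hat H$ is supported in $\mathsf N_1(x)\cap\{|\xi|\ge1/\ell\}$, then $\|\chi H\|\lesssim\ell^{1/4}\|H\|_{L^1}+\tau(H)$.*

*Proof.* Let $\hat\varphi$ be smooth, equal to $1$ for $|\xi|\le1/2$ and to $0$ for $|\xi|\ge1$. Put $\hat\psi(\xi)=\hat\varphi(\xi/2)-\hat\varphi(\xi)$ and $\ell_j=2^{-j}\ell$. Then
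$$H=\varphi_\ell*H+\sum_{j\ge0}\psi_{\ell_j}*H.$$
For a Schwartz function $k$, and $H$ supported in $U$, the function $\chi\cdot(k_\ell*H)=\int H(y)\chi k_{y,\ell}\,dy$ is a Bochner integral of multiples of atoms.

For (i), multiply $H$ by a cutoff supported in $U$ and equal to $1$ on ${\rm supp}\,\chi$. Write $\psi=\sum_i\partial_i\psi^i$ with Schwartz functions $\psi^i$. Then $\psi_{\ell_j}*H=\ell_j\sum_i\psi^i_{\ell_j}*\partial_iH$, and $\sum_j\ell_jw(y,\ell_j)\lesssim\ell w(y,\ell)$ by (5).

For (ii), split $H=H_1+H_2$ by a cutoff, with $H_1$ supported in $B(x,\epsilon)$ and $\|H_2\|_{W^{1,1}}\lesssim\tau(H)$. Part (i) bounds $\chi H_2$. Let $\hat\psi^0$ be $\hat\psi$ times a conical cutoff equal to $1$ on $\mathsf N_2(x)$ and supported in $\mathsf N_3(x)$. Outside $\mathsf N_2(x)$, the projection of $\xi$ on $P$ has length at least $\theta|\xi|$. So
$$\psi=\psi^0+\sum_{i=1}^{u+1}\partial_{v_i}\psi^i,$$
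where $(v_i)$ is an orthonormal basis of $P$ and the $\psi^i$ stay in a bounded set of Schwartz functions. The terms $i\ge1$ are treated as in (i). The term $\psi^0$ gives atoms of type II, of total cost $\lesssim\ell^{1/4}\|H_1\|_{L^1}$.

In (iii) we have $H=\sum_j\psi^0_{\ell_j}*(H_1+H_2)$. The part with $H_1$ has just been bounded. By (i) at scale $\ell_j$, the $j$-th term with $H_2$ contributes $\lesssim\ell_j^{1/2}\|\nabla H_2\|_{L^1}$. ∎

In particular
$$\|\chi H\|\lesssim\ell^{-1/2}\|H\|_{L^1(U)}+\ell^{1/2}\|\nabla H\|_{L^1(U)}\qquad(0<\ell\le1).\tag{7}$$
By Rellich's theorem, $H\mapsto\chi H$ is thus compact from $W^{1,1}$ to $\mathcal B_{a,\alpha}$. Its range is dense. Multiplication by $B\in\mathcal C^1$ is bounded on $\mathcal B_{a,\alpha}$, since (7) gives $\|(B-B(x))\chi k_{x,\ell}\|\lesssim\ell^{1/2}\|B\|_{\mathcal C^1}$.

**11. Action of the flow on atoms.**

We omit the index $a$ in this section and the next. Let $1\le t\le T$, $x\in\bar U$, $x'=f^tx$ and $D=D_xf^t$.

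Suppose that $H$ is supported in $\bar U$ and $|H|+\ell|\nabla H|\le\ell^{-d}(1+|y-x|/\ell)^{-d-1}$. Then $\mathcal L^tH=\chi\mathcal L^tH$, so Lemma 10(i) and (5) give
$$\|\mathcal L^tH\|\le C_Tw(x',\ell)\le C'_Tw(x,\ell).\tag{8}$$

To get constants independent of $T$ we linearize. The map $S(\eta)=(f^{-t}(x'+\ell\eta)-x)/\ell$ is bi-Lipschitz, with $S(0)=0$, $D_0S=D^{-1}$ and $\|D^2S\|\le C_T\ell$. Put $D_*k=|\det D|^{-1}k\circ D^{-1}$. Using Taylor's formula for $|\eta|\le1/(C_T\ell)$, and the decay of $k$ elsewhere, we find
$$\mathcal L^t(\chi k_{x,\ell})=\chi(x)\,\chi\cdot(D_*k)_{x',\ell}+\chi e_{x',\ell},\qquad\|e\|_{W^{1,1}}\le C_T\ell.$$
The last term has norm at most $C_T\ell^{1/2}$, by (7). For the main term, the tail $\tau$ in Lemma 10 is at most $C_T\ell$.

Let $\ell$ be small, depending on $T$. For an atom of type II, Lemma 10(iii) and (C1) give
$$\|\mathcal L^t(\chi k_{x,\ell})\|\lesssim e^{-\lambda t/4}\ell^{1/4}+C_T\ell^{1/2}.\tag{9}$$
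For any profile, any plane $P\subset\mathsf C_4(x)$ and any $m\in[1/C_T,C_T]$, Lemma 10(ii) with the plane $DP$ and the scale $m\ell$ gives
$$\|\mathcal L^t(\chi k_{x,\ell})\|\lesssim\int_{\ell|D\eta|<\epsilon}\Big(|k|+m\max_{v\in P,\,|Dv|=1}|\partial_vk|\Big)\,w(x'+\ell D\eta,m\ell)\,d\eta+C_T\ell^{1/2}.\tag{10}$$

By (8) and (9), $\mathcal L^t$ is bounded on $\mathcal B_{a,\alpha}$, uniformly for $1\le t\le T$. It is strongly continuous in $t$, by (7) and density. So $Q_z$ is an entire family of bounded operators.

**12. Lemma.** *Let $\delta=\alpha\lambda/2$ and $\vartheta_z=e^{-\delta}\int g(t)e^{-t\,{\rm Re}\,z}dt$. If $\|\mu\|\le1$ and $n\ge0$, then*
$$Q_z^n\mu=\vartheta_z^n\nu+\sum_{j=0}^n\vartheta_z^jQ_z^{n-j}(\chi H_j),\qquad\|\nu\|\le C_z,\quad\|H_j\|_{W^{1,1}}\le C_z,\tag{11}$$
*with $C_z$ independent of $a$. In particular, the essential spectral radius of $Q_z$ is at most $\vartheta_z$.*

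*Proof.* We shall find $n_1,n_2,\ell_0$ such that each atom $\mathfrak a=\chi k_{x,\ell}$ with $\ell\le\ell_0$ satisfies
$$\|Q_z^n\mathfrak a\|<\vartheta_z^n\,{\rm cost}(\mathfrak a)\qquad\text{for }n=n_1\text{ or for }n=n_2.\tag{12}$$
This suffices. Decompose $\mu$ into atoms, apply (12), decompose again, and continue. Stop when an atom has scale $>\ell_0$, or when fewer than $\max(n_1,n_2)$ steps remain. The atoms stopped at time $j$ for the first reason give $\vartheta_z^j\chi H_j$. The others give $\vartheta_z^n\nu$. The bound on the essential spectral radius follows from compactness and Nussbaum's formula.

We have $Q_z^n=\int_n^{2n}g_n(t)e^{-zt}\mathcal L^tdt$. In each case below we gain a factor $e^{-\alpha\lambda t}\le e^{-2\delta n}$, which absorbs the implied constants for large $n$. The constants $n_1,J,\Gamma,n_2,1/\ell_0$ are chosen large, in this order. Atoms of type II satisfy (12) with $n=n_1$, by (9). For type I there are three cases.

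*Case 1: $|\mathcal X(x)|\ge\Gamma\ell$ and $\mathcal X(x)\in\mathsf C_4(x)$.* Take $n=n_1$ and $e=\mathcal X(x)/|\mathcal X(x)|$. Write $k=k^\flat+\partial_ek'$, where
$$k^\flat=\frac1J\int_0^Jk(\cdot-se)\,ds,\qquad k'=\int_0^J(1-s/J)\,k(\cdot-se)\,ds.$$
We have
$$\chi\cdot(\partial_ek')_{x,\ell}=\frac\ell{|\mathcal X(x)|}\big[{\rm div}(\chi k'_{x,\ell}\mathcal X)+H\big],$$
where $H/C_J$ satisfies the hypothesis of (8). Use $\mathcal L^t{\rm div}(\,\cdot\,\mathcal X)=-\partial_t\mathcal L^t$ and integrate by parts in $t$. By (8), the contribution of $\partial_ek'$ to $\|Q_z^n\mathfrak a\|$ is at most $C_{n,z,J}\Gamma^{-1}w(x,\ell)$. This is negligible for large $\Gamma$.

To $k^\flat$ we apply (10), with a plane $P\subset\mathsf C_4(x)$ containing $e$, and $m=e^{\lambda t}|\mathcal X(x)|/|\mathcal X(x')|$. If $v\in P$ and $|Dv|=1$, then $|v\wedge e|\le1/m$ by (C3). So the parenthesis in (10) is at most $|k^\flat|+|\nabla k^\flat|+C_n|\partial_ek^\flat|$. Its integral is $\lesssim1+C_n/J\lesssim1$.

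Since $\mathcal X(x')\in\mathsf C_1(x')$, the function $\beta$ vanishes on a ball of radius $\asymp|\mathcal X(x')|$ around $x'$. Hence, as $\Gamma\to\infty$,
$$\frac{w(x'+\ell D\eta,m\ell)}{w(x,\ell)}\le\Big(\frac{m|\mathcal X(x')|}{|\mathcal X(x)|}\Big)^{-\alpha}+o(1)=e^{-\alpha\lambda t}+o(1),$$
uniformly for bounded $\eta$. This ratio is dominated by $C_n(1+|\eta|)^{1/2}$, and (12) follows.

*Case 2: $|\mathcal X(x)|\ge\Gamma\ell$ and $\mathcal X(x)\notin\mathsf C_4(x)$.* Take $n=n_1$. Now $\beta(x)\asymp|\mathcal X(x)|$. For those $t$ with $\mathcal X(x')\in\mathsf C_1(x')$ we have $\beta(x')=0$, and (8) gives $\|\mathcal L^t\mathfrak a\|\le C_n\Gamma^{-K\alpha}w(x,\ell)$.

For the other $t$, use (10) with $P=E(x)$ and $m=m(D)$. By (C2), the ratio $\varrho=|\mathcal X(x')|/|\mathcal X(x)|$ is at most $e^{-\lambda t}m$. As $\Gamma\to\infty$, the ratio of weights becomes, in the same sense as above,
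$$\lesssim(m\varrho)^{-\alpha}(\varrho/m)^{K\alpha}\le e^{2L\alpha t-K\alpha\lambda t}=e^{-\alpha\lambda t}.$$

*Case 3: $|\mathcal X(x)|<\Gamma\ell$.* Take $n=n_2$. The point $x$ is within $O(\Gamma\ell)$ of an equilibrium $\sigma$. At the price of a factor $C_\Gamma$ we may assume that $x=\sigma$, so that the cost is $\ell^{-2\alpha}$.

Use (10) with $P=E^{cu}_\sigma$, and $m$ the least singular value of $D|P$. Let $m'$ be the greatest singular value, attained at the unit vector $e$. By (C3), $mm'\ge e^{\lambda t}$. Write $\eta=\eta^s+\eta^{cu}$. Then
$$|\mathcal X(\sigma+\ell D\eta)|\gtrsim\ell m'|\langle\eta^{cu},e\rangle|.$$
Also $\beta(\sigma+v)\lesssim|v^s|+|v|^2$, and $|D\eta^s|\le m|\eta^s|$ by (C2). For small $\ell$ this gives
$$w(\sigma+\ell D\eta,m\ell)\lesssim e^{-\alpha\lambda t}\ell^{-2\alpha}\,|\langle\eta^{cu},e\rangle|^{-\alpha}(1+|\eta|).$$
The last two factors are integrable against $(1+|\eta|)^{-d-4}$. Taking $n_2$ large absorbs $C_\Gamma$. ∎

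**13. Proposition.** *Let $\alpha_1=\alpha_0/(K+2)$. There is $c>0$ such that, for small $a$,*
$$\|Q_a^n\mu-\mu(1)\rho_a\|_{a,\alpha_1}\lesssim e^{-cn}\|\mu\|_{a,\alpha_1},\qquad\|\rho_a\|_{a,\alpha_1}\lesssim1.$$
*Here $\rho_a$ is an SRB measure whose basin has full measure in $U$. For $a=0$ the same holds with any $\alpha\le\alpha_0$ in place of $\alpha_1$, with constants depending on $\alpha$.*

*Proof.* Let first $a=0$. Take $\mu\in\chi W^{1,1}$ with $\mu(1)=0$, take $B\in\mathcal C^1$, and put $s_n=(Q_0^n\mu)(B)$. This sequence is bounded. By (4), $s_{n+1}-s_n\to0$ and $(Q_0^n\mu)(\tilde B_0)-\bar ts_n\to0$. By (H), (3) and (4), $s_n$ therefore tends to $0$ in Cesàro mean.

Let $\Pi$ be the spectral projection of $Q_0$ for the eigenvalues of modulus $\ge1$. It has finite rank by Lemma 12. The sequence $(Q_0^n\Pi\mu)(B)=s_n+o(1)$ is an exponential polynomial with bases of modulus $\ge1$. It is bounded, its differences tend to $0$, and its Cesàro limit is $0$, so it vanishes. Thus $\Pi\mu=0$. By density, $Q_0$ has spectral radius $<1$ on $\{\mu:\mu(1)=0\}$. This gives the estimate for $a=0$, with some fixed vector $\rho$ of mass $1$.

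Now let $\|\mu\|_{a,\alpha_1}\le1$ and $\mu(1)=0$, and use (11) with $z=0$. For fixed $n$, the differences $(Q_a^{n-j}-Q_0^{n-j})(\chi H_j)$ are bounded in $W^{1,1}$ and tend to $0$ in $L^1$ as $a\to0$, uniformly in $\mu$. By (7) they tend to $0$ in norm. By (6) and the case $a=0$, $\alpha=\alpha_0$,
$$\Big\|Q_0^{n-j}(\chi H_j)-\rho\int\chi H_j\Big\|_{a,\alpha_1}\lesssim e^{-c(n-j)},$$
where we may take $c\le\delta$. Taking masses in (11) gives $|\sum_j\vartheta_0^j\int\chi H_j|\lesssim e^{-\delta n}$. Altogether
$$\|Q_a^n\mu\|_{a,\alpha_1}\le C(n+1)e^{-cn}+o(1)\qquad(a\to0).$$
This is at most $1/2$ for a suitable $n$ and all small $a$. The stated estimates follow. The limit $\rho_a$ is a probability measure by positivity. It is invariant because $Q_a$ commutes with the flow.

It remains to find the basin. Let $B\in\mathcal C^1$ with $\rho_a(B)=0$. Choose independently $x$ with density proportional to $\chi$, and $t_1,t_2,\ldots$ with density $g$. Put $Y_j=\tilde B_0(f_a^{t_1+\dots+t_j}x)$. Up to normalization, the expectation of $Y_jY_{j+i}$ is
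$$\big(Q_a^i(\tilde B_0\,Q_a^j\chi)\big)(\tilde B_0)=O(e^{-ci}).$$
So $n^{-1}\sum_{j<n}Y_j\to0$ almost surely. Integrate over the $t_j$ and use (3), (4). We find that the time average of $B$ tends to $0$ for almost every $x\in U_0$, hence for almost every $x\in U$. A countable dense set of functions $B$ concludes the proof. ∎

**14. The sensitivity $R$ of an orbit.**

The set $\Lambda_0$ contains the unstable manifolds of its equilibria, so it contains a point $x_*$ with $\mathcal X(x_*)\ne0$. We have $\mathcal X(x_*)\in E^{cu}$, since otherwise $\mathcal X$ would be unbounded along the past orbit. Let $V$ be a complement of $\mathcal X(x_*)$ in $E^{cu}_{x_*}$.

Fix a smooth probability density $\kappa$ supported very near $x_*$. Below, $\mathcal D$ is any small closed $u$-dimensional disk near $x_*$ parallel to $V$. We have $V\oplus\mathbf R\mathcal X_a(x)\subset\mathsf C_1(x)$ on $\mathcal D$.

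Fix a small parameter value $b$ and write $f^t=f_b^t$. All estimates will be uniform in $b$ and $\mathcal D$. For $x\in\mathcal D$ and $T\ge1$, let $N=\lfloor T\rfloor$ and, for $0\le k\le N$,
$$t_k=kT/N,\quad x_k=f^{t_k}x,\quad e_k=\mathcal X_b(x_k),\quad D_k=D_{x_k}f^{T/N},\quad P_k=D_xf^{t_k}(V\oplus\mathbf Re_0).$$
Then $e_k\in P_k\subset\mathsf C_1(x_k)$. By (C3), the map $P_{k+1}/\mathbf Re_{k+1}\to P_k/\mathbf Re_k$ induced by $D_k^{-1}$ has norm at most
$$\nu_k=\min\big(|e_{k+1}|/|e_k|,\ 1/m(D_k)\big).$$
Define
$$\mu_N=1,\qquad\mu_k=\max(1,\nu_k\mu_{k+1}),\qquad R(x,T)=\max_k\mu_k/|e_k|.$$
Note that $\mu_k\asymp\mu_{k+1}$. We shall see that the orbit can be followed over a parameter interval of length about $1/R$.

**15. Lemma.** *For every $\varepsilon>0$ we have $\int_{\mathcal D}R(x,T)^p\,dx\le C_\varepsilon e^{\varepsilon T}$.*

*Proof.* By (C1) there is $\epsilon_0>0$ such that, for $y\in\bar U$,
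$$y'-y\in\mathsf C_4(y),\quad|y'-y|\le\epsilon_0\quad\Longrightarrow\quad f^1y'-f^1y\in\mathsf C_4(f^1y).\tag{13}$$
Take the balls $B'_\sigma$ disjoint, away from $x_*$, and of diameter $<\epsilon_0$. Take smaller concentric balls $B_\sigma$ with $f^tB_\sigma\subset B'_\sigma$ for $|t|\le2$.

*Reduction to passages near equilibria.* If $x_k$ is in no $B_\sigma$, then $|e_k|\asymp1$ and $\mu_k\le\max_i|e_i|/|e_k|\lesssim1$. Otherwise $k$ belongs to a maximal run $k_0\le k\le k_1$ of indices with $x_k\in B_\sigma$. By (C4),
$$\mu_k\lesssim e^{\lambda_\sigma^+(t_{k_1}-t_k)},\qquad|e_k|\gtrsim e^{-\lambda_\sigma^+(t_k-t_{k_0})},$$
where $\lambda_\sigma^+$ is replaced by $0$ if $\sigma$ is not Lorenz-like. So, summing over Lorenz-like $\sigma$,
$$R^p\lesssim1+\sum_\sigma\ \sum_{1\le j\le T+1}\ \sum_{i\ge0}e^{p\lambda_\sigma^+i}\,1_{Z(\sigma,j,i)},$$
where $Z(\sigma,j,i)$ is the set of $x\in\mathcal D$ with $f^tx\in B'_\sigma$ for $j-1\le t\le j+i+1$.

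Thicken $\mathcal D$ to $W=\{f^sx:x\in\mathcal D,|s|\le s_0\}$, small enough that its chords lie in $\mathsf C_4$. Let $Y$ be the set of $y\in W$ with $f^ty\in B'_\sigma$ for $j\le t\le j+i$. The measure of $Z(\sigma,j,i)$ is $\lesssim{\rm vol}\,Y$. In view of (2), it is enough to prove
$${\rm vol}\,Y\le C_\varepsilon e^{\varepsilon j}e^{-\gamma_\sigma\lambda_\sigma^-i}.\tag{14}$$

*A pressure estimate.* Consider the compact space of triples $(a,y,P)$, with $|a|\le a_0$ small, $y\in\bar U$, and $P\subset\mathsf C_4(y)$ a plane. The time-one maps act on it. We claim that the continuous function $-\log|\det(D_yf_a^1|P)|$ has pressure $\le0$.

An ergodic measure for this action is the lift, by $P=E^{cu}$, of an ergodic measure on some $\Lambda_a$. If the latter sits at an equilibrium, its entropy is $0$, and $\log|\det|>0$ by (C3). If not, the flow direction has Lyapunov exponent $0$, so the other exponents in $E^{cu}$ are positive by (C3). Ruelle's inequality [23] (entropy is at most the sum of the positive exponents) then bounds the entropy by the integral of $\log|\det|$. The variational principle [26] proves the claim.

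Consequently, every set $F\subset W$ which is $(j,\epsilon_0)$-separated for $f^1$ satisfies
$$\sum_{y\in F}|\det(D_yf^j|T_yW)|^{-1}\le C_\varepsilon e^{\varepsilon j}.\tag{15}$$

*Proof of* (14). Let $\pi$ be the orthogonal projection on $E(\sigma)$, and $\Theta=\pi f^{j+i}|Y$. Each fiber of $\Theta$ is $(j,\epsilon_0)$-separated. Otherwise two of its points would stay $\epsilon_0$-close up to time $j+i$. By (13) their final chord would lie in $\mathsf C_4$, where $\pi$ is injective.

By (C4), the Jacobian of $\Theta$ is $\gtrsim e^{(\gamma_\sigma-1)\lambda_\sigma^-i}|\det(D_yf^j|T_yW)|$. If $B'_\sigma$ is small, an orbit staying in it for time $i$ ends within $O(e^{-\lambda_\sigma^-i})$ of the local unstable manifold of the equilibrium. That manifold has dimension $u$, so ${\rm vol}\,\Theta(Y)\lesssim e^{-\lambda_\sigma^-i}$. The area formula and (15) now give (14). ∎

For $t\ge0$ and $\zeta=(x,s)\in\mathcal D\times[1,\infty)$, put
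$$\Phi_h(\zeta)=f_b^t\,f_{b+h}^s\,x,\qquad T=s+t.$$
Let $B$ be a ball on which $E$ varies by less than $\theta$, and let $\pi$ be the orthogonal projection on the value of $E$ at its center. Put $J_h(\zeta)=|\det D_\zeta(\pi\Phi_h)|$.

**16. Lemma.** *Suppose that $\Phi_0(\zeta)\in B$, and let $R_*=CT^CR(x,T)$, with $C$ a large constant. There is a curve $\zeta(h)$, $|h|\le1/R_*$, with $\zeta(0)=\zeta$, along which $\pi\Phi_h(\zeta(h))$ is constant. As functions of $R_*h\in[-1,1]$, the quantities*
$$\zeta(h)-\zeta,\qquad\Phi_h(\zeta(h)),\qquad\log\big(J_h(\zeta(h))/J_0(\zeta)\big)$$
*have $\mathcal C^p$ norm $\lesssim1$.*

*Proof.* Let $S_k=Df^{t_k-T}(\ker\pi)$, a subspace at $x_k$. By (C1) it meets $\mathsf C_4(x_k)$ only at $0$, so the splittings $P_k\oplus S_k$ are uniformly transverse. Put $\ell_k=\mu_k/(NR)$. The definitions and (C2) give
$$\frac1{NR}\le\ell_k\le\frac{|e_k|}N,\qquad\ell_k\asymp\ell_{k+1},\qquad\nu_k\ell_{k+1}\le\ell_k,\qquad\|D_k|S_k\|\,\ell_k\le\ell_{k+1}.\tag{16}$$

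*The equations.* Write $h=h'/(NR)$. We look for points $x_k+\ell_kv_k$, $0\le k\le N$, and durations $\tau_k=T/N+\ell_k\eta_k/|e_k|$, $0\le k<N$, with
$$v_0\in V,\qquad v_N\in S_N,\qquad v_k\in(P_k\cap e_k^\perp)\oplus S_k\quad(0<k<N).$$
Choose $k_*$ with $t_{k_*}\le s\le t_{k_*+1}$, and put $\Delta=\sum_{k\ge k_*}\tau_k-t$. Define
$$F_k=f_{b+h}^{\tau_k}\quad(k<k_*),\qquad F_{k_*}=f_b^{\tau_{k_*}}\circ f_b^{-\Delta}f_{b+h}^\Delta,\qquad F_k=f_b^{\tau_k}\quad(k>k_*).$$
The composition of these maps is $f_b^tf_{b+h}^{s'}$, where $s'=\sum\tau_k-t$. So a solution of
$$\mathcal F_k(h',v,\eta):=\ell_{k+1}^{-1}\big(F_k(x_k+\ell_kv_k)-x_{k+1}\big)-v_{k+1}=0\qquad(0\le k<N)$$
gives the required point $\zeta(h)=(x+\ell_0v_0,s')$. We use supremum norms on sequences. Note that $\mathcal F(0)=0$, and that $s'$ and $\Delta$ are affine in $\eta$ with slope at most $1$.

*The derivative $D\mathcal F$ is bounded in $\mathcal C^p$ on the unit ball.* For derivatives in $h'$ and $v$, this follows from (16), since the flow is $\mathcal C^{p+1}$. Differentiation through $\tau_k$ produces
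$$\frac{\ell_k}{\ell_{k+1}}\,D_yf_a^{\tau_k}\,\frac{\mathcal X_a(y)}{|e_k|},\qquad y=x_k+\ell_kv_k,\quad a\in\{b,b+h\}.$$
This is bounded in $\mathcal C^p$ because $1/(NR)\le\ell_k\le|e_k|$. At the step $k_*$, the point $y$ is first replaced by $y'=f_b^{-\Delta}f_{b+h}^\Delta y$. We have
$$\partial_\Delta y'=h\,(Df_b^{-\Delta}\,X)(f_{b+h}^\Delta y),$$
and $|h|\le\ell_{k_*}$. So $(y'-x_{k_*})/\ell_{k_*}$ is bounded in $\mathcal C^{p+1}$, and the same argument applies.

*The derivative $D_{(v,\eta)}\mathcal F(0)$ has an inverse of norm $\lesssim N$.* At $h=0$ nothing depends on $\Delta$. With $y_k=\ell_kv_k$, we must solve
$$D_ky_k+\ell_k\eta_k\,e_{k+1}/|e_k|-y_{k+1}=d_{k+1},\qquad|d_{k+1}|\le\ell_{k+1}.$$
The $S$-components are found by forward recursion, starting from $0$ at $k=0$. The $P$-components modulo $e_k$ are found by backward recursion, starting from $0$ at $k=N$. By the last two inequalities of (16), each $d_j$ contributes $O(\ell_k)$ to $y_k$. This determines $y_k$ uniquely, with $|y_k|\lesssim N\ell_k$. The remaining component of the equation determines $\eta_k=O(N)$.

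The implicit function theorem now gives a solution for $|h'|\le1/(CN^C)$, with $\mathcal C^p$ norm at most $CN^C$. Increase $C$ in the definition of $R_*$. Then the solution, as a function of $R_*h$, has $\mathcal C^p$ norm at most $c_0/N$, with $c_0$ as small as we wish. This proves the first two bounds.

*The Jacobian.* Let $D_k(h)$ be the spatial derivative of $F_k$ along the solution. Then $D_k(h)-D_k$ has $\mathcal C^p$ norm $\lesssim c_0/N$, and
$$D_\zeta\Phi_h(v,\tau)=D_{N-1}(h)\cdots D_0(h)\,(v+\tau\mathcal X_{b+h})\qquad(v\in V,\ \tau\in\mathbf R).$$
Put $M_k(h)=D_k(h)^{\wedge(u+1)}/|\det(D_k|P_k)|$. By (C2) and uniform transversality, all products $M_k(0)\cdots M_j(0)$ have norm $\lesssim1$. Expand $M_{N-1}(h)\cdots M_0(h)$ in the differences $M_k(h)-M_k(0)$, in the Banach algebra $\mathcal C^p$. It differs from its value at $0$ by $\lesssim(1+Cc_0/N)^N-1\lesssim c_0$. Since $\pi|P_N$ has a bounded inverse, $J_h(\zeta(h))/J_0(\zeta)=1+O(c_0)$ in $\mathcal C^p$. ∎

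**17. Proposition.** *Let $A\in\mathcal C^p$, $n\ge2$, $t\ge0$, and $F(h)=(Q_{b+h}^n\kappa)(A\circ f_b^t)$. Let $\mathcal T$ be the Taylor polynomial of $F$ at $0$ of degree $\lfloor p\rfloor$. For small $b,h$ and every $\varepsilon>0$,*
$$|F(h)-\mathcal T(h)|\le C_\varepsilon e^{\varepsilon(n+t)}\|A\|_{\mathcal C^p}|h|^p.$$

*Proof.* By Fubini's theorem we may replace $F$ by
$$F(h)=\int A(\Phi_h\zeta)\,G(\zeta)\,d\zeta,\qquad G(x,s)=\kappa(x)g_n(s),$$
where $G$ is supported in the interior of $\mathcal D\times[n-1,2n+1]$. The derivatives of $G$ are bounded independently of $n$. Assume $\|A\|_{\mathcal C^p}\le1$.

Suppose first that $A\ge0$ has compact support in a ball $B$ as above. Let $Z$ be the set of $\zeta\in\mathcal D\times[n-1,2n+1]$ with $\Phi_0\zeta\in B$, and let $Z_h=\{\zeta\in Z:R_*|h|\le1\}$. The curves of Lemma 16 are integral curves of the $\mathcal C^1$ field $-(D_\zeta\pi\Phi_h)^{-1}\partial_h\pi\Phi_h$. So $\zeta\mapsto\zeta(h)$ is injective on $Z_h$, with Jacobian $J_0(\zeta)/J_h(\zeta(h))$. Therefore
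$$F(h)\ge\int_{Z_h}I(h,\zeta)\,d\zeta,\qquad I(h,\zeta)=A(\Phi_h\zeta(h))\,G(\zeta(h))\,\frac{J_0(\zeta)}{J_h(\zeta(h))}.\tag{17}$$

Let $\sum_{j<p}I_j(\zeta)h^j$ be the Taylor polynomial of $I$. By Lemma 16, $|I_j|\lesssim R_*^j$, and the remainder is $O((R_*|h|)^p)$ on $Z_h$. On $Z\setminus Z_h$, the polynomial itself is $O((R_*|h|)^p)$. By Lemma 15,
$$F(h)\ge\sum_{j<p}h^j\int_ZI_j\,d\zeta-C_\varepsilon e^{\varepsilon(n+t)}|h|^p.\tag{18}$$

For fixed $n,t$, the function $R_*$ is bounded on $Z$, and $Z$ is a neighborhood of the support of $(A\circ\Phi_0)G$. So for sufficiently small $h$ we have $Z_h=Z$, and (17) is an equality. The polynomial in (18) is therefore $\mathcal T$.

By a partition of unity, the lower bound on $F-\mathcal T$ holds for all $A\ge0$. Apply it to $1+A$ and to $1-A$. For a constant observable $F$ is constant, so we obtain both bounds for $A$. ∎

**18. Proof of Theorem A.**

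Proposition 13 provides $\rho_a$, and gives
$$|\rho_a(B)-(Q_a^n\kappa)(B)|\lesssim e^{-cn}\|B\|_{\mathcal C^1}.\tag{19}$$

*Smoothness.* Let $\Delta_h^k$ denote the $k$-th difference in $a$ with step $h>0$, where $k=\lfloor p\rfloor+1$. By (19) and Proposition 17 with $t=0$,
$$|\Delta_h^k\rho_a(A)|\lesssim e^{-cn}+C_\varepsilon e^{\varepsilon n}h^p.$$
Take $n\approx(p/c)\log(1/h)$. We get $|\Delta_h^k\rho_a(A)|\le C_{p'}h^{p'}$ for every $p'<p$. The function $a\mapsto\rho_a(A)$ is continuous by (19). The characterization of Hölder classes by differences shows that it is $\mathcal C^{p'}$ for all $p'<p$. Since $p$ may be taken arbitrarily close to $\min(q,r-1,\gamma)$, the smoothness assertion follows.

*Meromorphic continuation.* Now take $1<p<2$, and put
$$\mu_h=(\rho_h-\rho_0)/h,\qquad Y(t)=\lim_{h\to0}\mu_h(A\circ f_0^t).$$
Use Proposition 17 with $b=0$, and (19) with $\|A\circ f_0^t\|_{\mathcal C^1}\lesssim e^{Lt}$. Take $n\approx c^{-1}(Lt+p\log(1/h))$. Since $\mu_{2h}-\mu_h=(\rho_{2h}-2\rho_h+\rho_0)/2h$, we find for every $\varepsilon>0$
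$$|(\mu_{2h}-\mu_h)(A\circ f_0^t)|\le C_\varepsilon e^{\varepsilon t}h^{(p-1)/2}.\tag{20}$$

Let $h_j=2^{-j}h_0$ with $h_0$ small. Put $\nu_0=\mu_{h_0}$ and $\nu_j=\mu_{h_j}-\mu_{h_{j-1}}$. Then $Y(t)=\sum_j\nu_j(A\circ f_0^t)=O(e^{\varepsilon t})$. For ${\rm Re}\,z>0$, its Laplace transform is $\hat Y=\sum_j\hat Y_j$, where by (3)
$$\hat Y_j(z)=\int_0^\infty e^{-zt}\nu_j(A\circ f_0^t)\,dt=\big((1-Q_{0,z})^{-1}\nu_j\big)(\tilde A_z).$$
The last expression is taken in $\mathcal B_{0,\alpha}$ with $\alpha=\alpha_1/(K+2)$, at first for large ${\rm Re}\,z$. By (6) and Proposition 13, $\|\nu_j\|_{0,\alpha}\lesssim2^j$.

For ${\rm Re}\,z>-\delta/2$ we have $\vartheta_z<1$. By Lemma 12 and the analytic Fredholm theorem, $(1-Q_{0,z})^{-1}$ is meromorphic in this half-plane. Since $\nu_j(1)=0$, Proposition 13 with (3), (4) shows that the bounded function $\nu_j(A\circ f_0^t)$ has time average $0$. Hence $z\hat Y_j(z)\to0$ as $z\downarrow0$, and $\hat Y_j$ is regular at $0$.

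To sum the series, fix $y\in\mathbf R$. Consider the circles of center $1+iy$ and radii $1-\delta_*$, $1+\delta_*$, $1+\delta/4$. Let $\mathcal P$ be a polynomial cancelling the poles of $(1-Q_{0,z})^{-1}$ in the largest closed disk. Then $\mathcal P\hat Y_j$ is $O(2^{-j(p-1)/2})$ on the smallest circle, by (20), and $O(2^j)$ on the largest.

By Hadamard's three circles theorem, $\mathcal P\hat Y_j$ is exponentially small in $j$ on the middle circle, provided $\delta_*$ is small. The choice of $\delta_*$ depends only on $p$ and $\delta$, not on $y$. So $\hat Y$ is meromorphic for ${\rm Re}\,z>-\delta_*$. It is regular at $0$, because each $\hat Y_j$ is, and the series converges uniformly on a small circle around $0$.

*The derivative.* Invariance of $\rho_a$ gives $\rho_a(\mathcal X_a\cdot\nabla(A\circ f_0^t))=0$, that is,
$$\rho_a\big(X\cdot\nabla(A\circ f_0^t)\big)=-\frac d{dt}\,\mu_a(A\circ f_0^t).$$
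Integrate in $t$ and let $a\to0$. We obtain
$$\int_0^T\rho_0\big(X\cdot\nabla(A\circ f_0^t)\big)\,dt=Y(0)-Y(T).$$
As $Y$ grows subexponentially, an integration by parts shows that $\Psi(\omega)$ converges for ${\rm Im}\,\omega>0$, and that
$$\Psi(\omega)=Y(0)+i\omega\,\hat Y(-i\omega).$$
This gives the continuation of $\Psi$, and $\Psi(0)=Y(0)=\frac d{da}\rho_a(A)|_{a=0}$. ∎

## APPENDIX

**1. Proof of Theorem B (i) and (ii).**

Let $f$ map a compact interval $I$ into a compact subset of its interior. Assume that $f$ is smooth, with $\inf|f'|>1$, apart from finitely many discontinuities $c$. On each side of each $c$, let $f(x)={\rm const}\pm|x-c|^{1/\gamma}$ near $c$.

The geometric Lorenz construction [17], [3], with one saddle for each discontinuity, gives a $\mathcal C^\infty$ flow with a section $I\times[-1,1]$. The return map has first coordinate $f(x)$ and strongly contracts the second coordinate. Each saddle is linear, with eigenvalues $\gamma,-1,-K'$, where $K'$ is large. The return time $\tau(x)$ has logarithmic singularities at the discontinuities. The attracting set is sectional hyperbolic, with exponent $\gamma$.

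Both our examples will have two further properties. First, $f(x)=1-|x|^{1/\gamma}$ for small $x<0$. Second, every interval contains a subinterval which some iterate of $f$ maps diffeomorphically onto a neighborhood of $0$.

Take $X$ in the $x$-direction, supported in a flow box on the return path of the branch to the left of $0$. We choose it so that this branch is composed with the time-$a$ flow of a field supported near $1$ and equal to $\partial_x$ close to $1$. For $a>0$, the new map $f_a$ sends $(-a^\gamma,0)$ onto $(1,1+a)$.

The function $1/f_a'$ vanishes at the discontinuities and has integrable derivative. So the transfer operator $\mathcal M_a$ of $f_a$ satisfies, for $H\in W^{1,1}$ vanishing on $\partial I$,
$$\|(\mathcal M_aH)'\|_{L^1}\le\|H'/f_a'\|_{L^1}+\|(1/f_a')'H\|_{L^1}\le\vartheta\|H'\|_{L^1}+C\|H\|_{L^1},$$
with $\vartheta<1$ and $C$ independent of $a$. Hence $f_a$ has an invariant probability $\nu_a$ whose density has uniformly bounded variation. For $a=0$, the same inequality and the second property show that $\nu_0$ is unique and that its basin has full measure. It lifts to the flow in the usual way [3], so (H) holds.

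The density of $\nu_a$ is $\gtrsim1$ on at least one interval of a fixed fine partition of $I$. By the second property, applied to these finitely many intervals, and by continuity in $a$, it is $\gtrsim1$ near $0$. Thus
$$\nu_a\big((1,1+a)\big)\gtrsim a^\gamma\quad(a>0),\qquad\nu_a(\tau)\asymp1.$$
Suppose that the integral $\bar A$ of $A$ up to the next return depends only on $x$. Since the basin of $\rho_a$ has full measure, the ergodic theorem gives $\rho_a(A)=\nu_a(\bar A)/\nu_a(\tau)$.

(i) Take $I$ slightly larger than $[-1,1]$. Let $f$ be odd, with increasing branches, a single discontinuity at $0$, and
$$f(0^+)=-1,\qquad f(2/5)=-2/5,\qquad f(1)=2/5.$$
The mean slopes $3/2$ and $4/3$ allow $\inf f'>1$. The points $0,\pm2/5$ define an irreducible Markov partition of $[-1,1]$. So the second property holds, and $\Lambda_0$ is transitive.

Choose $A$, supported in flow boxes on the two return paths, with $\bar A(x)={\rm sign}\,x$. Put $\phi(x)={\rm sign}\,x$ for $|x|>2/5$, and $\phi(x)=0$ otherwise. Checking each interval of the partition, we find
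$$\bar A=\phi-\phi\circ f_a+1_{\{x>1\}}\qquad\nu_a\text{-almost everywhere}.$$
So $\nu_a(\bar A)=\nu_a\{x>1\}$. This is $0$ for $a\le0$, and $\gtrsim a^\gamma$ for $a>0$.

(ii) Take $I=[-2,3]$, with discontinuities at $-1,0,1,2$. Let the branch on $(1,2)$ decrease from $2$ to $-1$, and let every other branch increase from $-1$ to $1$. This map is Markov and has the second property.

Let $A\ge0$ be supported near the saddle attached to the discontinuity $2$, equal to $1$ close to it, and independent of the strong stable coordinate in the trapping region. For $a\le0$ we may take $\nu_a$ carried by the invariant interval $(-1,1)$, where $\bar A=0$. For $a>0$, the interval $(1,1+a)$ is mapped onto $(2-a^{1/\gamma},2)$, where $\bar A\gtrsim\log(1/a)$. So $\nu_a(\bar A)\gtrsim a^\gamma\log(1/a)$. ∎

**2. Proof of Theorem B (iii).**

Let $\phi_a(x)$ be a family of circle diffeomorphisms, jointly $\mathcal C^r$, with $\phi_0={\rm id}$. Suspend the solenoid over $x\mapsto2x$, and insert the isotopy from ${\rm id}$ to $\phi_c$ in a collar of the section. This gives a $\mathcal C^r$ family of vector fields $\mathcal Y_c$. Regard $c$ as a new coordinate, and put $\mathcal X=\mathcal Y_c-c\,\partial_c$ and $X=\partial_c$.

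For small $a$, the field $\mathcal X+aX$ has an Axiom A attractor in $\{c=a\}$. For a suitable smooth $A$ supported in another collar,
$$\rho_a(A)=\int\cos(2\pi x)\,H_a(x)\,dx,$$
where $H_a$ is the invariant density of $x\mapsto\phi_a(2x)$. It remains to choose $\phi_a$.

Fix a nonzero $\psi\in\mathcal C_c^\infty(1,2)$. Let $\phi_a={\rm id}$ for $a\le0$. For $2^{-j}\le a\le2^{1-j}$, with $j$ large, put
$$s(a)=j^{-1}2^{-j(r-1)}\psi(2^ja),\qquad H_a(x)=1+s(a)\sum_{i=0}^j\cos(2\pi2^ix),$$
and define $\phi_a$ by
$$\int_x^{\phi_a(x)}H_a=-s(a)\,\frac{\sin(2\pi2^jx)}{2\pi2^j}.$$
The doubling map sends the density $H_a$ to $H_a-s(a)\cos(2\pi2^jx)$, and $\phi_a$ sends this back to $H_a$. So $H_a$ is the invariant density, and $\rho_a(A)=s(a)/2$.

In the variables $(2^ja,2^jx)$, all derivatives of $H_a$ are bounded. Hence the derivatives of order $m$ of $\phi_a(x)-x$ in $(a,x)$ are $O(j^{-1}2^{j(m-r)})$, and the family is $\mathcal C^r$. But $\rho_a(A)$ vanishes for $a\le0$ and is not $O(a^p)$ for any $p>r-1$. So it is not $\mathcal C^p$.

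Finally let $r=2$. Take smooth functions $\psi_j$ with disjoint supports shrinking to $0$, such that $\psi_j=1$ near a point $a_j$. Put
$$\phi_a(x)=x+\sum_j\psi_j(a)\int_0^{a-a_j}v_j(x+s)\,ds,$$
where the $v_j$ are trigonometric polynomials. The $j$-th term has $\mathcal C^2$ norm at most $C_j\|v_j\|_{\mathcal C^1}$. Near $a_j$ the family is smooth, and the response formula for expanding circle maps [8] gives
$$\frac d{da}\rho_a(A)\Big|_{a=a_j}=-\sum_{n\ge0}\int v_j'(x)\cos(2\pi2^nx)\,dx.$$
The series $\sum_n\cos(2\pi2^nx)$ is not a measure, because a lacunary Fourier series of a measure has square summable coefficients [28]. We can therefore choose $v_j$ with $C_j\|v_j\|_{\mathcal C^1}\le2^{-j}$ and with the above derivative larger than $j$. The family is then $\mathcal C^2$, and $a\mapsto\rho_a(A)$ is not Lipschitz near $0$. ∎
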